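# The critical Sobolev trace equation: classification without finite energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1<p<n$. We prove that every nonzero nonnegative local weak solution of the Euler–Lagrange equation of the $L^p$ Sobolev trace inequality on $\mathbb R^n_+$ is an extremal of that inequality. No energy, boundedness or decay assumption is made. This removes the finite-energy hypothesis from a theorem of Y. Zhou. The result extends to anisotropic operators and to interior and boundary terms of either sign, except on an explicit curve of coefficients where it is false. We also obtain nonexistence in the subcritical range. The main idea is to insert in the Obata–Serrin–Zou identity a cutoff function evaluated at the base point of the osculating bubble.

## 1. Introduction

Throughout, $n\ge2$, $1<p<n$, $p'=\frac p{p-1}$ and $q_*=\frac{n(p-1)}{n-p}$. We write $x=(x',x_n)$, $\mathbb R^n_+=\{x_n>0\}$, $\mathbb H=\{x_n\ge0\}$, $B_R^+=B_R\cap\mathbb R^n_+$ and $t_\pm=\max(\pm t,0)$.

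### 1.1. Previous results

Consider
$$
-\Delta_pu=a\,u^{\frac{np}{n-p}-1}\ \text{ in }\mathbb R^n_+,\qquad -|\nabla u|^{p-2}\partial_nu=b\,u^{q_*}\ \text{ on }\partial\mathbb H. \tag{1.1}
$$
For $a=0$, $b=1$ this is the Euler–Lagrange equation of the sharp Sobolev trace inequality. Nazaret [15] proved that inequality for all $p$, and Maggi and Neumayer [13] characterized its extremals.

For $p=2$, Escobar [6] classified solutions under a decay assumption. The assumption was removed by Li and Zhu [11], Chipot, Shafrir and Fila [4], and B. Ou [16]. Hu [8] treated subcritical boundary exponents. These unconditional results use the Kelvin transform, which is unavailable for $p\ne2$.

For $p\neq2$ and $b\ne0$, the best classification known to us is due to Zhou [23, Theorems 1.1 and 1.2]. It covers $a=0$, $b=1$ and $a>0$, $b=\pm1$, under the **finite-energy assumption**
$$u\in L^{np/(n-p)}(\mathbb R^n_+),\qquad \nabla u\in L^p(\mathbb R^n_+).$$
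Yu and Zhou [21] proved nonexistence of $C^2$ solutions for $a=b=1$ in a region of subcritical exponents. For $a=0$, $b=1$ they obtained nonexistence for boundary exponents $p-1\le q<\frac{(n-1)(p-1)}{n-p}$.

For the critical equation in the whole space, integral methods removed the finite-energy assumption in restricted ranges of $p$; see Catino, Monticelli and Roncoroni [2] and Q. Ou [17], and see [3] for convex cones. Zhang [22] recently settled the whole-space problem for all $1<p<n$. Le [10] extended this to anisotropic operators, and He, Sun and Wang [7] to manifolds with nonnegative Ricci curvature. These proofs pass through a first-contact argument and a Schoen-type Harnack inequality. By reflection, Zhang's theorem covers (1.1) for $a>0$, $b=0$. It does not apply when $b\ne0$.

### 1.2. New results

**Theorem A.** *Let $1<p<n$. Let $u\ge0$, $u\not\equiv0$, belong to $W^{1,p}(B_R^+)$ for every $R$ and be a weak solution of*
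$$\Delta_pu=0\ \text{ in }\mathbb R^n_+,\qquad |\nabla u|^{p-2}\partial_nu=-u^{q_*}\ \text{ on }\partial\mathbb H .$$
*Then, for some $\lambda>0$ and $x_0'\in\mathbb R^{n-1}$,*
$$u(x)=\Big(\frac{n-p}{p-1}\Big)^{\frac{n-p}p}\left(\frac{\lambda^{2/p}}{|x'-x_0'|^2+(x_n+\lambda)^2}\right)^{\frac{n-p}{2(p-1)}}.$$

This is a special case of a more general theorem. Let $F$ be a norm on $\mathbb R^n$ such that $F^2$ is $C^2$, with positive definite Hessian, away from the origin. Let $F_*$ be the dual norm, and put $\mathcal A=\nabla(F^p/p)$. For the Euclidean norm, $\operatorname{div}\mathcal A(\nabla u)=\Delta_pu$. Fix
$$a,b\in\mathbb R,\qquad p-1<q\le q_*,\qquad r=p'q-1 .$$
For $q=q_*$ we have $r=\frac{np}{n-p}-1$. We study
$$-\operatorname{div}\mathcal A(\nabla u)=a\,u^r\ \text{ in }\mathbb R^n_+,\qquad-\mathcal A(\nabla u)\cdot e_n=b\,u^q\ \text{ on }\partial\mathbb H.\tag{1.2}$$
A *solution* is a function $u\ge0$ that lies in $W^{1,p}(B_R^+)$ for every $R$ and satisfies
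$$\int_{\mathbb H}\mathcal A(\nabla u)\cdot\nabla\varphi=a\int_{\mathbb H}u^r\varphi+b\int_{\partial\mathbb H}u^q\varphi\qquad\text{for all }\varphi\in C_c^\infty(\mathbb R^n).$$
Define
$$\kappa=\frac a{r+1},\qquad L(Y)=\frac{F_*(Y)^{p'}}{p'}+\kappa,\qquad \mu=\min_{Y_n\ge b}L(Y)=\kappa+\frac1{p'}\Big(\frac{b_+}{F(e_n)}\Big)^{p'}.$$

**Theorem B.** *Assume $\mu\ne0$.*

1. *If $q=q_*$ and $\mu>0$, the nonzero solutions of (1.2) are exactly the bubbles*
$$u(x)=\left[\frac{p\,\lambda}{n-p}\,L\Big(\frac{x-x_0}\lambda+be_n\Big)\right]^{-\frac{n-p}p},\qquad\lambda>0,\quad x_0\in\partial\mathbb H.\tag{1.3}$$
2. *If $q<q_*$ or $\mu<0$, the only solution is $u\equiv0$.*

We have $\mu>0$ whenever $a>0$, and whenever $a=0<b$. So Theorem B removes the finite-energy hypothesis from both theorems of [23], for all $1<p<n$. It also covers $a<0$ and general norms, which [23] does not treat. For $a=0<b$, part 2 gives nonexistence in the whole range $p-1<q<q_*$.

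The hypothesis $\mu\neq0$ is necessary: whenever $\mu=0$ there are one-dimensional solutions (Remark 5.1). We do not classify the solutions in that case.

### 1.3. The method

Let $q=q_*$, and put
$$v=\tfrac{n-p}pu^{-\frac p{n-p}},\quad X=\mathcal A(\nabla v),\quad Z=X-be_n,\quad P=\frac{L(X)}v,\quad E=DX-P\,\mathrm{Id}.$$
The goal is to prove $E=0$. An integral identity gives
$$\int\varphi\, v^{1-n}|E|^2\le C\int v^{1-n}|E|\,|Z|\,|\nabla\varphi|\qquad(\varphi\ge0).$$
The identity goes back to Obata [9], Serrin and Zou [18], and Ciraolo, Figalli and Roncoroni [5]. In the half-space it is a rewriting of Zhou's combination of the Serrin–Zou and Pohozaev identities. With an ordinary cutoff $\varphi$, estimating the right side requires information at infinity or a restriction on $p$.

The new ingredient is the choice of $\varphi$. On a bubble, the point $x-Z/P$ is the constant $x_0$. For a general solution, its derivative is $O(|E|/P)$ wherever $L(X)$ is bounded below by a positive constant. We evaluate the cutoff at this point rather than at $x$. The error is then *quadratic* in $E$. It can be absorbed as long as the displacement $Z/P$ is small compared with the distance to $\partial B_R$. Where the displacement is larger, we truncate it; there $v$ is large and the error is bounded pointwise. The remaining region, where $L(X)$ is small or negative, is controlled by the boundary condition.

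Constants $c,C>0$ depend only on $n,p,q,a,b,F$, unless a subscript shows a further dependence. Integrals without a domain are over $\mathbb H$. Local Sobolev spaces on relatively open subsets of $\mathbb H$ are understood up to $\partial\mathbb H$.

## 2. Preliminaries

Let $\Phi=F^p/p$. Its Legendre transform is $\Phi^*=F_*^{p'}/p'\in C^1(\mathbb R^n)$, so $L=\Phi^*+\kappa$. The map $\mathcal A$ is odd, strictly monotone and homogeneous of degree $p-1$, with inverse $\nabla\Phi^*$. For $\xi\ne0$,
$$\Phi^*(\mathcal A(\xi))=\frac{\mathcal A(\xi)\cdot\xi}{p'}=\frac{F(\xi)^p}{p'},\qquad D\mathcal A(\xi)\xi=(p-1)\mathcal A(\xi),$$
and $c|\xi|^{p-2}\mathrm{Id}\le D\mathcal A(\xi)\le C|\xi|^{p-2}\mathrm{Id}$.

From now on, $u\not\equiv0$ is a solution of (1.2).

### 2.1. Standard local facts

**(R1) Local boundedness.** We have $u\in L^\infty_{\rm loc}(\mathbb H)$, by Moser iteration at critical growth; see [14] and [23, Lemmas 2.1 and 4.2]. We recall why only local information is needed. For $s\ge0$ put $w=u\min(u,M)^s$. Testing with $\eta^pu\min(u,M)^{ps}$, where $\eta\geq 0$ is a cutoff, gives
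$$\int|\nabla(\eta w)|^p\le C(1+s)^p\Big(\int|\nabla\eta|^pw^p+\int u^{r+1-p}(\eta w)^p+\int_{\partial\mathbb H}u^{q+1-p}(\eta w)^p\Big).$$
The two potentials lie in $L^{n/p}_{\rm loc}(\mathbb H)$ and $L^{(n-1)/(p-1)}_{\rm loc}(\partial\mathbb H)$. If $\eta$ has small support, the Sobolev and trace inequalities absorb the last two terms. Hence $u^{1+s}\in L^p_{\rm loc}$ implies $u^{1+s}\in W^{1,p}_{\rm loc}$. Both potentials therefore lie in every $L^t_{\rm loc}$, $t<\infty$, and the usual iteration applies.

**(R2) Gradient regularity.** A bounded weak solution of $\operatorname{div}\mathcal A(\nabla u)=f\in L^\infty$ is locally $C^{1,\alpha}$ [19]. This holds up to a flat boundary portion on which $\mathcal A(\nabla u)\cdot e_n=g(u)$ with $g$ Hölder continuous ([12, Theorem 2], in its local form). Thus $u\in C^1(\mathbb H)$.

**(R3) Harnack inequality** [20]. If $w\ge0$ solves $\operatorname{div}\mathcal A(\nabla w)=gw^{p-1}$ in a ball and $|g|\le K$, then $\sup w\le C'\inf w$ on any smaller concentric ball. Here $C'$ depends only on $n,p,F,K$ and the radii. Since $r+1>p$, it follows that $u>0$ in $\mathbb R^n_+$.

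### 2.2. Change of unknown

Define a real number $N\ge n$ by
$$q=\frac{N(p-1)}{N-p},\qquad\text{so that}\qquad r+1=\frac{Np}{N-p}.$$
Then $N=n$ exactly when $q=q_*$. To a positive $C^1$ function $w$ we associate $V=\frac{N-p}pw^{-p/(N-p)}$. Since $\nabla V=-w^{-N/(N-p)}\nabla w$,
$$\mathcal A(\nabla V)=-w^{-q}\mathcal A(\nabla w).\tag{2.1}$$
Take the divergence and use $w^{r-q}=\frac{N}{(r+1)V}$. For every real $\tilde a$ we obtain, in the weak sense,
$$\operatorname{div}\mathcal A(\nabla V)-\frac NV\Big(\Phi^*(\mathcal A(\nabla V))+\frac{\tilde a}{r+1}\Big)=w^{-q}\big(-\operatorname{div}\mathcal A(\nabla w)-\tilde aw^r\big).\tag{2.2}$$

Let $v=\frac{N-p}pu^{-p/(N-p)}$. Problem (1.2) is invariant under
$$v(x)\mapsto \rho^{-1}v(x_0+\rho x),\qquad\rho>0,\quad x_0\in\partial\mathbb H.\tag{2.3}$$

### 2.3. Pointwise bounds

Let $B$ be the closed ball with center $e_n$ and radius $1/2$.

**Lemma 2.1.** *Let $M=\max_Bv$. Put $\theta=0$ if $a,b\ge0$, and $\theta=1$ otherwise. Then $u>0$ on $\mathbb H$, and*
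$$v(x)\le C(M+\theta)(1+|x|)^{p'}\qquad(x\in\mathbb H).$$

*Proof.* Define $t>0$ by $t^{1-p'}=C_0(M+\theta)$. On the closure of $\Omega=\mathbb H\setminus B$ put
$$V(x)=t\Big[\Phi^*\Big(\frac{x-e_n}t\Big)-\kappa_-\Big]=C_0(M+\theta)\,\Phi^*(x-e_n)-t\kappa_- .$$
Choose $C_0$ so large that $C_0\Phi^*(x-e_n)\ge1$ on $\Omega$, $t\kappa_-\le\theta$ and $tb_-\le1$. This is possible independently of $M$: if $\theta=0$ then $\kappa_-=b_-=0$, and if $\theta=1$ then $t\le C_0^{1-p}$. It follows that $V\ge M$ on $\overline\Omega$.

We have $\mathcal A(\nabla V)=(x-e_n)/t$. With $\tilde a=-a_-$, the left side of (2.2) equals $(n-N)/t\le0$. So the function $w$ corresponding to $V$ satisfies
$$\operatorname{div}\mathcal A(\nabla w)\ge a_-w^r\ \text{ in }\Omega,\qquad \mathcal A(\nabla w)\cdot e_n=w^q/t\ge b_-w^q\ \text{ on }\partial\mathbb H.$$
Moreover $w\le u$ on $\partial B$, and $w\to0$ at infinity. For $\varepsilon>0$, the function $\varphi=(w-u-\varepsilon)_+$, extended by zero to $B$, is therefore Lipschitz with compact support in $\Omega$. Testing with it gives
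$$\int\big(\mathcal A(\nabla w)-\mathcal A(\nabla u)\big)\cdot\nabla\varphi\le-a_-\int(w^r-u^r)\varphi-b_-\int_{\partial\mathbb H}(w^q-u^q)\varphi\le0 .$$
By strict monotonicity $\nabla\varphi=0$, so $\varphi=0$. Hence $u\ge w>0$ and $v\le V$ in $\Omega$. On $B$ we have $v\le M$. ∎

The next lemma is needed only when $a\le0$. In that case $\mu>0$ forces $b>0$.

**Lemma 2.2.** *If $a\le0<b$, then*
$$v(x)\ge c\,x_n,\qquad\text{and}\qquad v(x',s)\le C\,v(x',t)\quad\text{for }0\le s\le t.$$

*Proof.* By (2.3), it suffices to show that every nonzero solution satisfies $v(e_n)\ge c$, and $v\le Cv(e_n)$ on $\overline{B_1^+}$.

*Case $a=0$.* By (R3), $M\le Cv(e_n)$. Lemma 2.1, with $\theta=0$, gives $v\le Cv(e_n)$ on $\overline{B_1^+}$. Fix $0\le\eta\in C_c^\infty(B_1)$ with $\eta(0)=1$. Testing (1.2) with $\eta^pu^{1-p}$ and using Young's inequality, we get
$$b\int_{\partial\mathbb H}\eta^pu^{q+1-p}=p\int\frac{\eta^{p-1}}{u^{p-1}}\mathcal A(\nabla u)\cdot\nabla\eta-(p-1)\int\frac{\eta^p}{u^p}F(\nabla u)^p\le C.$$
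On $\overline{B_1^+}$ we have $u^{q+1-p}=c\,v^{1-p}\ge c\,v(e_n)^{1-p}$. Hence $v(e_n)\ge c$.

*Case $a<0$.* Fix a constant $t>0$ so small that $\Omega=\{x:L((x-e_n)/t)<0\}$ lies in $B$. On $\Omega$ put $V=-tL((x-e_n)/t)>0$. Then $\mathcal A(\nabla V)=-(x-e_n)/t$. With $\tilde a=a$, the left side of (2.2) equals $(N-n)/t\ge0$. So the corresponding $w$ satisfies $-\operatorname{div}\mathcal A(\nabla w)\ge aw^r$, and $w\to\infty$ at $\partial\Omega$. Testing with $(u-w)_+$ and using $a<0$ gives $u\le w$. Thus $v(e_n)\ge V(e_n)=t|\kappa|$.

By (2.3), $v\ge cx_n$ everywhere. Hence $|a|u^{r+1-p}=Cv^{-p}\le C$ on $B_{3/4}(e_n)$, and (R3) gives $M\le Cv(e_n)$. By Lemma 2.1, $v\le C(M+1)\le Cv(e_n)$ on $\overline{B_1^+}$. ∎

## 3. The integral identity

We now know that $v\in C^1(\mathbb H)$ and $v>0$. Set
$$X=\mathcal A(\nabla v),\qquad Z=X-be_n,\qquad P=\frac{L(X)}v .$$
These are continuous on $\mathbb H$. Testing (1.2) with $u^{-q}\varphi$ and computing as in (2.2) gives
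$$\int X\cdot\nabla\varphi=-N\int P\varphi-b\int_{\partial\mathbb H}\varphi\tag{3.1}$$
for every Lipschitz $\varphi$ with compact support in $\mathbb H$. That is,
$$\operatorname{div}Z=NP\ \text{ in }\mathbb R^n_+,\qquad Z_n=0\ \text{ on }\partial\mathbb H.$$
The boundary condition holds pointwise, by continuity.

We write $(DX)_{ij}=\partial_jX_i$ and use the Hilbert–Schmidt norm on matrices. We need two elementary facts.

**(F1)** Let $A$ and $Q$ be symmetric, and let $A$ have eigenvalues $0<\alpha_1\le\dots\le\alpha_n$. Then $\operatorname{tr}((AQ)^2)\ge\frac{\alpha_1}{\alpha_n}|AQ|^2$. Indeed, in an eigenbasis of $A$ we have $\operatorname{tr}((AQ)^2)=\sum\alpha_i\alpha_jQ_{ij}^2$ and $|AQ|^2=\sum\alpha_i^2Q_{ij}^2$.

**(F2)** Let $Y\in W^{1,2}(\mathbb H;\mathbb R^n)$ have compact support, and let $\tilde Y$ be of class $W^{1,2}$ in a relative neighborhood of that support. If $Y_n=\tilde Y_n=0$ on $\partial\mathbb H$, then
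$$\int\operatorname{tr}(D\tilde Y\,DY)=\int\operatorname{div}\tilde Y\,\operatorname{div}Y.$$
To see this, first cut off $\tilde Y$ away from the support of $Y$. Extend the tangential components of both fields evenly and their normal components oddly. The extensions lie in $W^{1,2}(\mathbb R^n)$, and both integrands are even in $x_n$. In $\mathbb R^n$ the identity follows by mollifying and integrating by parts twice.

**Lemma 3.1.** $X\in W^{1,2}_{\rm loc}(\mathbb H)$.

*Proof.* We truncate near the critical set, as is done in the interior in [7, Lemma 2.5]. Let $U=\{x\in\mathbb H:X(x)\ne0\}$. Near a point of $U$, the continuous field $\nabla v$ takes values in a ball on which $D\mathcal A$ is bounded and uniformly positive. Difference quotients in (3.1) give $v\in W^{2,2}_{\rm loc}(U)$. At boundary points one uses tangential quotients and recovers $\partial_n^2v$ from the equation. Thus, a.e. in $U$,
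$$DX=AQ,\qquad A=D\mathcal A(\nabla v),\quad Q=D^2v,$$
and $\operatorname{tr}((DX)^2)\ge c|DX|^2$ by (F1).

Let $\eta\in C_c^\infty(\mathbb R^n)$. If $b\ne0$, then $\partial\mathbb H\subset U$, and it suffices to consider $\eta$ supported in $\mathbb R^n_+$. Let $\zeta=\zeta_0(\Phi^*(X)/\varepsilon)$, where $\zeta_0$ is smooth and nondecreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. In $U$,
$$\nabla(\Phi^*(X))=(DX)^T\nabla v=QA\nabla v=(p-1)QX,\qquad |X||\nabla v|\le C\Phi^*(X).$$
Consequently
$$\nabla\zeta\cdot(DX\,X)=\frac{(p-1)\zeta_0'}{\varepsilon}\,QX\cdot AQX\ge0,\qquad |X||\nabla\zeta|\le C|DX|.$$
Apply (F2) to $Y=\eta^2\zeta^2X$ and $\tilde Y=Z$, and drop the nonnegative term just found. This gives
$$c\int\eta^2\zeta^2|DX|^2\le C\int\Big(|\eta|\zeta|DX|\big(|\nabla\eta||X|+|\eta P|\big)+\eta^2P^2+|\nabla\eta|^2|X|^2\Big).$$
By Young's inequality, and then Fatou's lemma as $\varepsilon\to0$,
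$$\int_U\eta^2|DX|^2\le C\int\big(\eta^2P^2+|\nabla\eta|^2|X|^2\big)<\infty.$$
The fields $\zeta X$ lie in $W^{1,2}_{\rm loc}(\mathbb H)$, converge uniformly to $X$, and satisfy $|D(\zeta X)|\le C|DX|\mathbf 1_U$. The lemma follows. ∎

Define $E=DX-P\,\mathrm{Id}\in L^2_{\rm loc}(\mathbb H)$. Since $(\nabla L)(X)=\nabla v$, the chain rule gives $P\in W^{1,2}_{\rm loc}(\mathbb H)$. Almost everywhere,
$$\nabla P=\frac{E^T\nabla v}v,\qquad\operatorname{tr}E=(N-n)P,\qquad\operatorname{tr}(E^2)\ge c|E|^2.\tag{3.2}$$
For the last inequality, apply (F1) to $E=A(Q-PA^{-1})$ on $U$. On $\{X=0\}$ we have $DX=0$ a.e., so $E=-P\,\mathrm{Id}$ there.

**Lemma 3.2.** *For every continuous $\varphi\in W^{1,2}(\mathbb H)$ with compact support in $\mathbb H$,*
$$\int\varphi\,v^{1-N}\big(\operatorname{tr}(E^2)+(N-n)P^2\big)=-\int v^{1-N}\,\nabla\varphi\cdot EZ.\tag{3.3}$$

*Proof.* The field $Y=\varphi v^{1-N}Z$ lies in $W^{1,2}(\mathbb H)$, has compact support, and satisfies $Y_n=0$ on $\partial\mathbb H$. Apply (F2) with $\tilde Y=Z$, using $DZ=E+P\,\mathrm{Id}$ and $\operatorname{div}Z=NP$. With (3.2), this yields
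$$\int\operatorname{tr}(E\,DY)=(N-1)\int P\operatorname{div}Y=(1-N)\int\nabla P\cdot Y=(1-N)\int\frac{\nabla v\cdot EY}v .$$
On the other hand, the product rule gives
$$\operatorname{tr}(E\,DY)=\varphi v^{1-N}\big(\operatorname{tr}(E^2)+P\operatorname{tr}E\big)+v^{1-N}\nabla\varphi\cdot EZ+(1-N)\frac{\nabla v\cdot EY}v .$$
Comparing the two formulas proves (3.3). ∎

## 4. The main estimate

Put
$$\gamma=(2p-1-N)_+,\qquad k=N+1+\gamma .$$
Since $N>p$, we have $\gamma<p-1$.

**Proposition 4.1.** *If $\mu>0$, then for every $R>0$*
$$\int_{B_R^+}(R-|x|)^k\,v^{1-N}|E|^2\le C\int_{B_R^+}v^\gamma .$$

*Proof.* Let $d(x)=(R-|x|)_+$ for $x\in\mathbb R^n$, and let
$$I=\int d^kv^{1-N}|E|^2 .$$
This is finite by Lemma 3.1. Let $\delta\in(0,\frac12]$, to be fixed at the end. Constants without a subscript $\delta$ do not depend on $\delta$.

**Step 1. The cutoff.** Put $\ell=\kappa$ if $a>0$, and $\ell=\mu/2$ if $a\le0$. Thus $\ell>0$. Define
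$$\Lambda=\max\{L(X),\ell\},\qquad m=(1+|Z|^2)^{1/2}.$$
The function $L$ is bounded below and grows like $|Y|^{p'}$, and $|\nabla v|\le C|X|^{p'-1}$. Hence
$$\Lambda\ge c\,m^{p'},\qquad|L(X)|\le C\Lambda,\qquad m|\nabla v|\le C\Lambda.\tag{4.1}$$
On $\mathbb H$ set
$$\tau=\min\Big\{\frac v\Lambda,\ \frac{\delta d}m\Big\},\qquad z(x)=x-\tau(x)Z(x),\qquad\psi(x)=d(z(x)).$$
These are continuous and belong to $W^{1,2}_{\rm loc}(\mathbb H)$. We have $|z-x|\le\tau m\le\delta d$, and $d$ is $1$-Lipschitz. Therefore
$$\tfrac12d\le\psi\le\tfrac32d,\qquad|\nabla\psi|\le|Dz|\quad\text{a.e.}\tag{4.2}$$
In particular $\psi$ has compact support.

**Step 2. The gradient of the cutoff.** Split $B_R^+$ into the three sets
$$S=\Big\{\frac v\Lambda>\frac{\delta d}m\Big\},\qquad T=\{L(X)<\ell\}\setminus S,\qquad G=B_R^+\setminus(S\cup T).$$
We claim that
$$|Dz|\le C\tau|E|+C\,\mathbf 1_{S\cup T}\qquad\text{a.e. in }B_R^+.\tag{4.3}$$
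Indeed,
$$Dz=(1-\tau P)\,\mathrm{Id}-\tau E-Z\otimes\nabla\tau ,$$
and $\tau|P|\le|L(X)|/\Lambda\le C$ everywhere. Two Sobolev functions have the same gradient a.e. on the set where they agree. We use this on each of the three sets.

- On $G$ we have $\Lambda=L(X)$ and $\tau P=1$, so the first term of $Dz$ vanishes. By (3.2), $\nabla\tau=-\tau\nabla P/P=-\tau E^T\nabla v/\Lambda$. By (4.1), $m|\nabla\tau|\le C\tau|E|$.
- On $T$ we have $\Lambda=\ell$ and $\tau=v/\ell$. So $m|\nabla\tau|=m|\nabla v|/\Lambda\le C$.
- On $S$ we have $\tau m=\delta d$, so $m\nabla\tau=\delta\nabla d-\tau\nabla m$. Since $|\nabla m|\le|DZ|\le|E|+\sqrt n|P|$, we get $m|\nabla\tau|\le C+\tau|E|$.

As $|Z|\le m$, this proves (4.3). Together with (4.2) and $\tau m\le\delta d$, it gives
$$|Z||\nabla\psi|\le C\delta\,d\,|E|+C\,m\,\mathbf 1_{S\cup T}.\tag{4.4}$$

**Step 3. Absorption.** For $\Sigma=S$ or $T$, let
$$J_\Sigma=\int_\Sigma d^{k-2}v^{1-N}m^2 .$$
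Take $\varphi=\psi^k$ in (3.3). By (3.2), (4.2), (4.4) and the Cauchy–Schwarz inequality,
$$I\le C\int d^{k-1}v^{1-N}|E||Z||\nabla\psi|\le C\delta I+C\,I^{1/2}(J_S+J_T)^{1/2}.$$
Hence, for all sufficiently small $\delta$,
$$I\le C(J_S+J_T).\tag{4.5}$$

**Step 4. The set $S$.** On $S$, (4.1) gives
$$\frac vd>\frac{\delta\Lambda}m\ge c\,\delta\,m^{\frac1{p-1}}\ge c\,\delta.$$
Thus $m^2\le C_\delta(v/d)^{2p-2}$, and $v/d$ is bounded below. Since $k-1-N=\gamma\ge2p-1-N$,
$$d^{k-2}v^{1-N}m^2\le C_\delta\,d^{\gamma}\Big(\frac vd\Big)^{2p-1-N}\le C_\delta\,d^\gamma\Big(\frac vd\Big)^{\gamma}=C_\delta\,v^\gamma .$$
Therefore
$$J_S\le C_\delta\int_{B_R^+}v^\gamma.\tag{4.6}$$

**Step 5. The set $T$.** We show that, for small $\delta$,
$$J_T\le C\delta^2I.\tag{4.7}$$
If $a>0$, then $L\ge\kappa=\ell$ and $T$ is empty. So let $a\le0$. Then $b>0$, and Lemma 2.2 applies.

On $T$ we have $\Lambda=\ell$. Hence $m\le C$ by (4.1), and $v\le\ell\delta d$. By Lemma 2.2,
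$$x_n\le C_1\delta\,d(x)\qquad\text{on }T.\tag{4.8}$$
We require $C_1\delta\le1$.

Since $\ell<\mu$, the compact set $\{L\le\ell\}$ is disjoint from $\{Y_n\ge b\}$. So there is a constant $\sigma>0$ such that
$$L(Y)>\ell\qquad\text{whenever }Y_n\ge b-\sigma.\tag{4.9}$$
For a.e. $x'$, the function $s\mapsto X_n(x',s)$ is locally absolutely continuous on $[0,\infty)$, with derivative $E_{nn}+P$. Fix such an $x'$ and regard all functions as functions of the last variable. Put
$$I(x')=\int_0^\infty d^kv^{1-N}|E|^2\,ds .$$

Suppose $(x',t)\in T$. Then $X_n(0)=b$, while $X_n(t)<b-\sigma$ by (4.9). Let $t_0\in(0,t)$ be the first point at which $X_n=b-\sigma$. By (4.9), $P>0$ on $[0,t_0]$. Hence
$$\sigma=-\int_0^{t_0}(E_{nn}+P)\,ds\le\int_0^t|E|\,ds,\qquad\text{so}\qquad\sigma^2\le t\int_0^t|E|^2\,ds .$$
For $0\le s\le t$ we have $d(t)\le d(s)$, and $v(t)^{1-N}\le Cv(s)^{1-N}$ by Lemma 2.2. It follows that
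$$d(t)^kv(t)^{1-N}\le C\,t\,I(x').$$
By (4.8), $d(0)\le d(t)+t\le2d(t)$ and $t\le C_1\delta d(0)$. Consequently, when $|x'|<R$,
$$\int_{\{t:\,(x',t)\in T\}}d^{k-2}v^{1-N}m^2\,dt\le\frac{C\,I(x')}{d(0)^2}\int_0^{C_1\delta d(0)}t\,dt\le C\delta^2I(x').$$
Integrating in $x'$ proves (4.7).

**Conclusion.** By (4.5), (4.6) and (4.7),
$$I\le C\delta^2I+C_\delta\int_{B_R^+}v^\gamma .$$
Fix $\delta$ small, depending only on $n,p,q,a,b,F$, and absorb the first term. ∎

## 5. Proof of the theorems

Let $u\not\equiv0$ be a solution of (1.2).

**The case $\mu>0$.** By Lemma 2.1, $v\le C_uR^{p'}$ on $B_R^+$ for $R\ge1$. Proposition 4.1 gives
$$\int_{B_{R/2}^+}v^{1-N}|E|^2\le C_uR^{\,n+\gamma p'-k}=C_uR^{\,n-N-1+\frac\gamma{p-1}} .$$
The exponent is negative, because $n\le N$ and $\gamma<p-1$. Letting $R\to\infty$, we obtain $E=0$.

By (3.2), $P$ is constant. On $\partial\mathbb H$ we have $X_n=b$, so $L(X)\ge\mu>0$ there. Thus $P=1/\lambda$ for some $\lambda>0$. Now $0=\operatorname{tr}E=(N-n)P$ forces $N=n$, that is, $q=q_*$.

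Next, $DZ=\lambda^{-1}\mathrm{Id}$, so $Z=(x-x_0)/\lambda$ for some $x_0\in\mathbb R^n$. Since $Z_n=0$ on $\partial\mathbb H$, we have $x_0\in\partial\mathbb H$. Finally,
$$v=\frac{L(X)}P=\lambda\,L\Big(\frac{x-x_0}\lambda+be_n\Big),$$
which is (1.3).

Conversely, let $q=q_*$ and $\mu>0$. The function $v$ just displayed satisfies $v\ge\lambda\mu>0$ on $\mathbb H$, and $\mathcal A(\nabla v)=(x-x_0)/\lambda+be_n$. By (2.1) and (2.2), the function (1.3) solves (1.2).

**The case $\mu<0$.** Choose $Y^0$ with $Y^0_n\ge b$ and $L(Y^0)=\mu$. By the Fenchel–Young inequality,
$$W:=(X-Y^0)\cdot\nabla v-L(X)=\Phi(\nabla v)-Y^0\cdot\nabla v-\kappa\ge-L(Y^0)=|\mu| .$$
Since $\Phi$ grows like $|\xi|^p$, it follows that $W\ge c(1+|\nabla v|)^p$. As $1/p'\le N/(N+1)$, we get
$$|X-Y^0|\le CW^{1/p'}\le CW^{\frac N{N+1}}.$$
For $\varphi\ge0$, (3.1) gives
$$\int(X-Y^0)\cdot\nabla\varphi+N\int P\varphi=(Y_n^0-b)\int_{\partial\mathbb H}\varphi\ge0 .$$
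Take $\varphi=d^{N+1}v^{-N}$, with $d=(R-|x|)_+$. Then
$$N\int\Big(\frac dv\Big)^{N+1}W\le(N+1)\int\Big(\frac dv\Big)^N|X-Y^0|\le C\int_{B_R^+}\Big[\Big(\frac dv\Big)^{N+1}W\Big]^{\frac N{N+1}} .$$
By Hölder's inequality, $\int(d/v)^{N+1}W\le CR^n$. Hence
$$\int_{B_{R/2}^+}v^{-N-1}\le CR^{\,n-N-1}\longrightarrow0\qquad(R\to\infty),$$
which is impossible. So there is no nonzero solution.

This proves Theorem B. Theorem A is the case $F=|\cdot|$, $a=0$, $b=1$, $q=q_*$, in which $L(Y)=|Y|^{p'}/p'$ and $\mu=1/p'$. ∎

**Remark 5.1 (sharpness).** Suppose $\mu=0$, and define $\alpha\ge0$ by $\alpha^{p-1}F(e_n)^p=|b|$. There are two cases.

- If $a=0$ and $b\le0$, then $u=1+\alpha x_n$ solves (1.2).
- If $a<0<b$, then $v=1+\alpha x_n$ has constant $X$, with $X_n=b$ and $L(X)=\mu=0$. By (2.1) and (2.2), the corresponding $u$ solves (1.2).

Thus the statement "every nonzero solution is a bubble" holds if and only if $\mu\ne0$.

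**Remark 5.2 (the whole space).** For $a>0$ and $b=0$, the set $T$ is empty, and the proof applies with $\mathbb H$ replaced by $\mathbb R^n$. It then gives a short alternative proof of the classification theorems of Caffarelli, Gidas and Spruck [1] and of Zhang [22] for the pure critical equation.
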